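\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{claim}[equation]{Claim}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\hm}{\omega}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\oB}{\overline{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
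\DeclareMathOperator{\CAP}{Cap}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title{Weak cone points, McMillan's theorem and harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31B15, 31A15, 31B25, 28A75, 60J45, 60J65}
\keywords{Harmonic measure, rectifiability, capacity, cone points, Brownian motion}

\begin{abstract}
For an arbitrary open set $\om\subset\ree$, $n\ge1$, we characterize the Borel sets $F\subset\pom$ on which Hausdorff measure $H^n$ is absolutely continuous with respect to harmonic measure: $H^n$-almost every point of $F$ must be the vertex of a cone in which the complement of $\om$ has a convergent Wiener series. We assume no connectivity, finiteness of measure, rectifiability or lower regularity. We then single out an explicit set $K_*$ of such points on which the two measures are mutually absolutely continuous, and outside of which they are mutually singular on every set of $\sigma$-finite $H^n$-measure. Finally, we show that the limiting directions from which Brownian motion approaches its exit point almost surely form a hemisphere if that point is in $K_*$, and the whole sphere if it is not. This extends McMillan's twist point theorem to all open sets in all dimensions and answers a question of Burdzy.
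\end{abstract}

\maketitle

\section{Introduction}

For a simply connected planar domain, the relation between harmonic measure $\hm$ and length is completely understood. By the theorems of McMillan \cite{Mc} and Pommerenke \cite{Po}, the two measures are mutually absolutely continuous on the set of cone points, the rest of $\hm$ lives on a set of zero length, and the domain twists around $\hm$-almost every point that is not a cone point. In $\ree$, mutual absolute continuity of $\hm$ and $H^n$ holds for Lipschitz domains \cite{Da} and chord-arc domains \cite{DJ}, and $H^n|_{\pom}\ll\hm$ holds for NTA domains whose boundary has finite measure \cite{Ba}. Either direction can fail for more general domains \cite{Z,Wu,BJ}.

Akman, Bortz, Hofmann and Martell \cite{ABHM} discovered that the direction $H^n\ll\hm$ needs no connectivity. They proved it for the complement of any closed $n$-rectifiable set of locally finite measure that satisfies a weak lower Ahlfors--David regularity condition (WLADR); see also \cite{Mo}. Rectifiability is necessary by \cite{AHM3TV}, but examples in \cite{ABHM} show that neither of the other two hypotheses can simply be deleted. Akman, Azzam and Mourgoglou \cite{AAM} then treated domains with ``big boundary'', meaning that $H^n_\infty(B(x,r)\setminus\om)\ge cr^n$ uniformly over balls centered on $\pom$, or on a ball's worth of $\pom$. For these they showed that $\hm$ and $H^n$ are mutually absolutely continuous on the cone points, and that a set of finite $H^n$-measure on which $\hm\ll H^n$ consists $\hm$-a.e.\ of cone points.

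In these works the thickness hypothesis produces cones, and hence Lipschitz domains, inside $\om$. In general there may be no such cones on a set where $H^n\ll\hm$. Our main result, Theorem \ref{T1}, replaces all the hypotheses by a condition that is necessary and sufficient in every open set: the cone may meet the complement, provided that the Wiener series of the intersection converges. Theorem \ref{T2} adds the direction $\hm\ll H^n$, and so describes geometrically the whole part of $\hm$ that is equivalent to a $\sigma$-finite piece of $H^n$.

We also prove the other half of McMillan's theorem, in the probabilistic form proposed by Burdzy. He showed in \cite{Bu1} that when planar Brownian motion leaves an open set, its limiting directions of approach to the exit point form a circle or a semicircle. He asked \cite[Problem 1]{Bu2} whether the analogous statement holds for every open set in higher dimensions. Theorem \ref{T3} says that it does, and that the hemisphere occurs exactly on the set given by Theorem \ref{T2}. We are not aware of an earlier solution. A stochastic proof of the planar twist point theorem was given by O'Neill \cite{ON}.

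Several ingredients come from earlier work. Our cone condition is a one-sided version of the weak double cone condition that Bishop \cite{Bi1} introduced for the planar two-phase problem. Lemmas \ref{Lhit} and \ref{Ltest} are forms of the Wiener criterion for minimal thinness (see \cite{AE}), of which we give direct proofs. Lemma \ref{Lside} is a pointwise version, for Lipschitz graphs, of the main lemma of \cite{AAM}; the idea of following the crossings of a surface appears in \cite{Ok,Wu,Bi2}. The rectifiability theorem of \cite{AHM3TV} is used for Theorem \ref{T2}(c) and the necessity in Theorem \ref{T1}, but not for Theorem \ref{T3}. The proof of the latter uses a union of cones, as in \cite{Mc,ABHM}. The main new difficulty is that this union is not contained in $\om$. We show, by a connectedness argument based on Lemma \ref{Lgap}, that the relevant Brownian paths are nevertheless rarely stopped inside it.

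Section \ref{Scounter} shows by examples that weak cones cannot be replaced by genuine ones, and that the extra condition in Theorem \ref{T2} is needed. In Appendix \ref{App} we extend Bishop's criterion for the mutual singularity of two harmonic measures to higher dimensions.

\section{Main Results}

Let $\om\subsetneq\ree$, $n\ge1$, be a nonempty open set. Choose a point $X_j$ in each component and put $\hm:=\sum_j2^{-j}\hm^{X_j}$. Thus $\hm(F)>0$ if and only if $\hm^X(F)>0$ for some $X\in\om$. We write $K=K(\om)$ for the set of \emph{weak cone points}, that is, the points $x\in\pom$ such that
$$
\sum_{k\ge0}\CAP\Big(2^k\big\{y\in\overline\Gamma\setminus\om:\ 2^{-k-1}\le|y-x|\le2^{-k}\big\}\Big)<\infty
$$
for some open circular cone $\Gamma$ with vertex $x$. The notation is explained in Section \ref{Sprelim}.

\begin{theorem}\label{T1}
Let $\om\subsetneq\ree$, $n\ge1$, be an open set. Then $K$ is $n$-rectifiable, and for every Borel set $F\subset\pom$,
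$$
H^n|_F\ll\hm\qquad\Longleftrightarrow\qquad H^n(F\setminus K)=0 .
$$
\end{theorem}

\begin{remark}
Under the hypotheses of \cite[Theorem 2.1]{ABHM}, or of its interior and local versions, it is shown there that almost every point is the vertex of a truncated cone contained in $\om$. The absolute continuity statements of that paper are thus cases of Theorem \ref{T1} in which the series has finitely many nonzero terms.
\end{remark}

For the opposite direction we remove from $K$ an explicit $H^n$-null set. Let
$$
K_*:=\Big\{x\in K:\ \liminf_{r\to0}\,r^{-n}H^n_\infty\big(\oB(x,r)\setminus\om\big)>0\Big\}.
$$

\begin{theorem}\label{T2}
Let $\om\subsetneq\ree$, $n\ge1$, be an open set.
\begin{enumerate}
\item[(a)] $K_*$ is contained in a countable union of Lipschitz graphs, and $H^n(K\setminus K_*)=0$.
\item[(b)] $\hm|_{K_*}\ll H^n|_{K_*}\ll\hm|_{K_*}$.
\item[(c)] If $F\subset\pom\setminus K_*$ is a Borel set of $\sigma$-finite $H^n$-measure, then $\hm|_F\perp H^n|_F$.
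\end{enumerate}
\end{theorem}

\begin{remark}
Planar harmonic measure lives on a set of $\sigma$-finite length \cite{Wo1}. So for $n=1$, part (c) says that $\hm|_{\pom\setminus K_*}$ lives on a set of zero length. For $n\ge2$ the $\sigma$-finiteness cannot be omitted, because of Wolff's snowflakes \cite{Wo2}.
\end{remark}

The same set governs the way in which Brownian motion $(\xi_t)$ leaves $\om$. Let $\tau$ be the exit time. When $\tau<\infty$, let $\Lambda\subset\mathbb S^n$ be the set of cluster points of
$$
\frac{\xi_t-\xi_\tau}{|\xi_t-\xi_\tau|}\qquad\text{as }t\uparrow\tau .
$$

\begin{theorem}\label{T3}
Let $\om\subsetneq\ree$, $n\ge1$, be an open set, and start Brownian motion at any point of $\om$. Almost surely on $\{\tau<\infty\}$, the set $\Lambda$ is a closed hemisphere if $\xi_\tau\in K_*$, and $\Lambda=\mathbb S^n$ if $\xi_\tau\notin K_*$.
\end{theorem}

Genuine cones reappear under a local capacity density condition, which is much weaker than the big boundary condition. The quantity $\kappa(y,r)$ is the normalized capacity of $\oB(y,r)\setminus\om$ (see Definition \ref{Dcap}).

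\begin{corollary}\label{C1}
Let $F\subset\pom$ be a Borel set. Suppose that for $H^n$-a.e.\ $x\in F$ there is $\rho>0$ with $\inf\{\kappa(y,r):y\in\pom\cap B(x,\rho),\ 0<r<\rho\}>0$. Then $H^n|_F\ll\hm$ if and only if $H^n$-a.e.\ point of $F$ is the vertex of a truncated open cone contained in $\om$.
\end{corollary}

\section{Preliminaries}\label{Sprelim}

We always write $E:=\ree\setminus\om$, and $H^n_\infty$ denotes Hausdorff content. A set is $n$-rectifiable if countably many rotated Lipschitz graphs cover $H^n$-almost all of it. A \emph{graph domain} is a set $D=\{(y,t)\in\rn\times\mathbb R:t>\varphi(y)\}$, in some orthonormal coordinates, with $\varphi$ Lipschitz.

Under $\PP^X$ the Brownian motion $\xi$ starts at $X$. It runs for all time and is not killed on $E$. For $A$ closed and $U$ open, let $T_A:=\inf\{t\ge0:\xi_t\in A\}$ and $\tau_U:=T_{\ree\setminus U}$, so that $\tau=\tau_\om=T_E$. Harmonic measure is $\hm^X_U(F)=\PP^X(\tau_U<\infty,\ \xi_{\tau_U}\in F)$, and $G_U$ is the Green function. We use standard probabilistic potential theory, for which see \cite{PS}. In particular, if two balls of radius comparable to $r$ are joined in an open set $V$ by a Harnack chain of boundedly many balls of such radii, then Brownian motion started in the first reaches the second before leaving $V$ with probability $\gtrsim1$.

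\begin{definition}[\bf Capacity]\label{Dcap}
For $A$ compact, let
$$
\CAP(A):=\inf\Big\{\int\big(\phi^2+|\nabla\phi|^2\big):\ \phi\in C_0^\infty(\ree),\ \phi\ge1\text{ on }A\Big\},
$$
and $\CAP_r(A):=\CAP(r^{-1}A)$. We set
$$
\kappa(x,r):=\CAP_r\big(E\cap\oB(x,r)\big),\qquad p(x,r):=\PP^x\big(\tau<\tau_{B(x,r)}\big).
$$
\end{definition}

The set function $\CAP_r$ is monotone and subadditive, and $\CAP_r\approx\CAP_s$ if $r\approx s$. Hence $\kappa(y,s)\lesssim\kappa(x,r)$ whenever $\oB(y,s)\subset\oB(x,r)$ and $s\approx r$. By Frostman's lemma (see \cite[Section 5.1]{AH}),
\begin{equation}\label{content}
r^{-n}H^n_\infty(A)\lesssim\CAP_r(A)\lesssim1\qquad\text{for compact }A\subset\oB(x,r).
\end{equation}
If $U$ has a Green function and $A\subset U$ is compact, then
\begin{equation}\label{equil}
\PP^Y(T_A<\tau_U)=\int G_U(Y,Z)\,d\mu(Z)
\end{equation}
for all $Y\in U$ outside a polar subset of $A$. Here $\mu$ is the equilibrium measure of $A$, whose mass is $\cp(A,U):=\inf\{\int|\nabla\phi|^2:\phi\in C_0^\infty(U),\ \phi\ge1\text{ on }A\}$. For $A=E\cap\oB(x,r)$ and $U=B(x,4r)$, this mass is comparable to $r^{n-1}\kappa(x,r)$. The bounds for the Green function of a ball then give
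\begin{align}
\PP^Y\big(\tau<\tau_{B(x,4r)}\big)&\gtrsim\kappa(x,r),\qquad|Y-x|\le2r,\label{lower}\\
\int\PP^Y\big(\tau<\tau_{B(x,r)}\big)\,d\nu(Y)&\le C(r/s)\,\kappa(x,r),\label{upper}
\end{align}
where $\nu$ is the uniform probability measure on a ball or sphere of radius $s$ contained in $\oB(x,r)$. Using \eqref{lower}, and then \eqref{upper} with the Markov property at $\tau_{B(x,s)}$, we get
\begin{equation}\label{pk}
\kappa(x,r)\lesssim p(x,4r),\qquad p(x,r)\le p(x,s)+C(r/s)\,\kappa(x,r)\quad(0<s<r).
\end{equation}

\begin{definition}[\bf Weak Cone Points]
For $v\in\mathbb S^n$ and $0<a<1$, let $\Gamma_a(v):=\bigcup_{t>0}B(tv,at)$. This is the open cone with axis $v$ and half-aperture $\arcsin a$. Put
\begin{align*}
A_k(x,v,a)&:=\big\{y\in x+\overline{\Gamma_a(v)}:\ 2^{-k-1}\le|y-x|\le2^{-k}\big\},\\
c_k(x,v,a)&:=\CAP_{2^{-k}}\big(E\cap A_k(x,v,a)\big).
\end{align*}
Then $K$ is the set of $x\in\pom$ such that $\sum_{k\ge0}c_k(x,v,a)<\infty$ for some $v$ and $a$.
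\end{definition}

For $n\ge2$, Wiener's criterion shows that this is the same as thinness of $E\cap(x+\overline{\Gamma_a(v)})$ at $x$. Countably many pairs $(v,a)$ suffice, and $c_k$ is upper semicontinuous in $x$, so $K$ is a Borel set. So is $K_*=K\cap E_*$, where $E_*$ is the union of the closed sets
$$
E_j:=\big\{x:\ H^n_\infty(E\cap\oB(x,r))\ge r^n/j\ \text{ for all }0<r<1/j\big\},\qquad j\ge1 .
$$
On subsets of a Lipschitz graph $\Sigma$ we have $H^n_\infty\approx H^n$. By the Lebesgue density theorem,
\begin{equation}\label{dens}
H^n\big((\Sigma\cap E)\setminus E_*\big)=0 .
\end{equation}

Given an open set $O$, the \emph{tails} of a path stopped at $\tau_O$ are the stopped paths $(\xi_{s+t})_t$ with $0\le s<\tau_O$.

\begin{lemma}[\bf Zero-One Law]\label{L01}
Let $\cG$ be a measurable set of paths stopped at $\tau_O$ that contains all tails of its members. If $\sup_{Y\in O}\PP^Y(\cG)<1$, then from any starting point in $O$, almost surely no tail of the path belongs to $\cG$.
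\end{lemma}

\begin{proof}
Let $\sigma_j\uparrow\tau_O$ be the exit times from an exhaustion of $O$ by relatively compact open sets. Let $\cG_j$ be the event that the tail at time $\sigma_j$ is in $\cG$. These events increase, and their union is the event that some tail is in $\cG$. For $j\ge i$ we have $\PP^{\xi_{\sigma_j}}(\cG)=\PP(\cG_j\,|\,\mathcal F_{\sigma_j})\ge\PP(\cG_i\,|\,\mathcal F_{\sigma_j})$. By L\'evy's theorem the last term tends to $1$ a.s.\ on $\cG_i$. Hence $\PP(\cG_i)=0$.
\end{proof}

We shall quote the following results. Parts (a)--(c) of the first are the standard estimates of \cite{Da,CFMS,JK}, combined with Harnack's inequality. Part (d) is Dahlberg's theorem \cite{Da}.

\begin{theorem}[Estimates in Lipschitz domains]\label{TLip}
Let $U$ be a graph domain, or a bounded domain that is star-shaped with respect to a ball. Let $\lambda\ge1$, $r>0$, $x\in\partial U$ and $Z\in U$ satisfy $|Z-x|\le\lambda r$ and $\dist(Z,\partial U)\ge r/\lambda$. The following hold, with constants depending only on $n$, $\lambda$ and the Lipschitz character of $U$.
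\begin{enumerate}
\item[(a)] $\hm_U^Z(B(x,r))\gtrsim1$.
\item[(b)] $G_U(Y,Z)\lesssim r^{1-n}$ if $|Y-Z|\ge r/\lambda$.
\item[(c)] $\hm_U^X(B(x,r))\lesssim r^{n-1}G_U(X,Z)$ if $X\in U$ and $\dist(X,\partial U)\ge r/\lambda$.
\item[(d)] $\hm_U^Z$ and $H^n|_{\partial U}$ are mutually absolutely continuous. If $F\subset\partial U\cap B(x,r)$ is Borel and $H^n(F)\ge\theta r^n$, then $\hm_U^Z(F)\ge c(\theta)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{Dv}; \cite[Corollary 15.16]{Ma}}]\label{TGMT}
Let $F\subset\ree$ be a Borel set.
\begin{enumerate}
\item[(a)] If $H^n(F)>0$, then $F$ has a compact subset of positive and finite $H^n$-measure.
\item[(b)] If $H^n(F)<\infty$ and $F$ is purely $n$-unrectifiable, then for each $v$ and $a$, the set $F\cap\big(x+(\Gamma_a(v)\cup\Gamma_a(-v))\big)$ has positive upper $n$-density at $H^n$-a.e.\ $x\in F$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1(b)]{AHM3TV}}]\label{T7}
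Let $U\subsetneq\ree$, $n\ge1$, be open and connected, and let $X\in U$. If $F\subset\partial U$, $H^n(F)<\infty$ and $H^n|_F\ll\hm_U^X$, then $F$ is $n$-rectifiable.
\end{theorem}

\section{Proofs of the main Theorems}

We begin with five lemmas about a fixed graph domain $D=\{t>\varphi(y)\}$, with boundary $\Sigma$ and vertical unit vector $e$. No relation between $D$ and $\om$ is assumed. In these lemmas, constants may depend on $n$ and on the Lipschitz constant $L$ of $\varphi$, which we take to be at least $1$. Note that $\tau_D<\infty$ almost surely.

Let $\Phi(y,t):=(y,\varphi(y)+t)$. For a half-open dyadic cube $I\subset\rn$ of side $\ell=\ell(I)$, put
$$
\Delta_I:=\Phi(I\times\{0\}),\qquad Q_I:=\Phi\big(\overline I\times[\ell/2,\ell]\big),\qquad Q_I^*:=\Phi\big(2\overline I\times[\ell/4,2\ell]\big).
$$
The boxes $Q_I$ cover $D$, and the boxes $Q_I^*$ have bounded overlap. Let $\gamma_I:=\CAP_{\ell(I)}(E\cap Q_I)$, so that $\gamma_I\lesssim1$, and define on $\Sigma$
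$$
S:=\sum_{\ell(I)\le1}\gamma_I1_{\Delta_I},\qquad S_J:=\sum_{I\subset J}\gamma_I1_{\Delta_I}.
$$

\begin{lemma}[\bf Hitting Estimate]\label{Lhit}
For every dyadic cube $J$ and every $X\in Q_J$,
$$
\int_{\Delta_J}\min(1,S_J)\,d\hm_D^X\lesssim\PP^X(\tau<\tau_D).
$$
\end{lemma}

\begin{proof}
Let $v_I(Y):=\PP^Y(T_{E\cap Q_I}<\tau_D)$. A cutoff, and the Poincar\'e inequality on vertical segments issuing from $\Sigma$, show that $\cp(E\cap Q_I,D)\approx\ell(I)^{n-1}\gamma_I$. By \eqref{equil} and Theorem \ref{TLip}(a),(b), for $Y\in\partial Q_I^*$ we have $v_I(Y)\lesssim\gamma_I$ and $\hm_D^Y(\Delta_I)\gtrsim1$. The Markov property at $T_{Q_I^*}$ gives
\begin{equation}\label{vup}
v_I(Y)\lesssim\gamma_I\,\hm_D^Y(\Delta_I),\qquad Y\in D\setminus Q_I^* .
\end{equation}
By \eqref{equil} and Theorem \ref{TLip}(c), we also have $v_I(X)\gtrsim\gamma_I\,\hm_D^X(\Delta_I)$ for $I\subset J$.

We truncate $S_J$ by setting
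\begin{equation}\label{trunc}
\cI_J:=\Big\{I\subset J:\sum_{I\subsetneq I'\subset J}\gamma_{I'}\le1\Big\},\qquad f_J:=\sum_{I\in\cI_J}\gamma_I1_{\Delta_I}.
\end{equation}
Then $f_J\approx\min(1,S_J)$. Let $N$ be the number of $I\in\cI_J$ such that $T_{E\cap Q_I}<\tau_D$. By \eqref{vup} and bounded overlap, $\EE^YN\lesssim1+\int f_J\,d\hm_D^Y\lesssim1$ for every $Y\in D$. None of the sets $E\cap Q_I$ is hit before time $\tau$. Therefore
$$
\int f_J\,d\hm_D^X\lesssim\EE^XN=\EE^X\big[\EE^{\xi_\tau}N;\ \tau<\tau_D\big]\lesssim\PP^X(\tau<\tau_D).\qedhere
$$
\end{proof}

\begin{lemma}[\bf Wiener Test on a Graph]\label{Ltest}\
\begin{enumerate}
\item[(a)] $\PP^X\big(\tau\ge\tau_D,\ S(\xi_{\tau_D})=\infty\big)=0$ for all $X\in D\cap\om$.
\item[(b)] If $F\subset\Sigma\cap E$ is Borel, $H^n(F)>0$ and $S<\infty$ on $F$, then $\hm(F)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is the event that the path leaves $D\cap\om$ at a point of $\{S=\infty\}\subset\Sigma$. Suppose that it has probability greater than $1-\eps$ for some $X$, say $X\in Q_J$. Then $\PP^X(\tau<\tau_D)<\eps$, while $\hm_D^X(\Delta_J\cap\{S_J=\infty\})\ge c-\eps$ by Theorem \ref{TLip}(a). For small $\eps$ this contradicts Lemma \ref{Lhit}. Now apply Lemma \ref{L01} with $O=D\cap\om$.

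(b) We may assume that $S\le C_0$ on $F$. Let $\cI$ be the family of cubes with $\ell(I)\le1$ and $\Delta_I\cap F\ne\varnothing$. For any finite nested chain in $\cI$, the sets $\Delta_I$ have a common point in $F$. Hence $\sum_{I\in\cI}\gamma_I1_{\Delta_I}\le C_0$ on all of $\Sigma$. Fix $X\in D$. By \eqref{vup}, $\sum_{I\in\cI}v_I(X)<\infty$. So almost surely only finitely many of the sets $E\cap Q_I$, $I\in\cI$, are hit before $\tau_D$.

The event $\{\xi_{\tau_D}\in F\}$ has positive probability by Theorem \ref{TLip}(d). By martingale convergence, $\hm_D^{\xi_t}(F)\to1$ as $t\uparrow\tau_D$, a.s.\ on this event. On the other hand, $\hm_D^Y(F)\le1-c$ if $Y\in Q_I$ and $\Delta_I\cap F=\varnothing$. Thus the path eventually visits only boxes $Q_I$ with $I\in\cI$, and their sizes tend to zero. It follows that for some rational $s$, with positive probability, $s<\tau_D$, the path avoids $E$ during $[s,\tau_D)$, and $\xi_{\tau_D}\in F$. The Markov property at time $s$ yields $Y\in\om$ with $\hm^Y(F)>0$.
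\end{proof}

\begin{lemma}[\bf Boxes and Cones]\label{Lbox}
Let $0<a\le1/(4L)$. For $H^n$-a.e.\ $x\in\Sigma$, we have $S(x)<\infty$ if and only if $\sum_kc_k(x,e,a)<\infty$.
\end{lemma}

\begin{proof}
We omit $e$ and $a$ from the notation, and let constants depend on $a$. Let $m\approx H^n|_\Sigma$ be the image of Lebesgue measure under $\Phi(\cdot,0)$. Let $F\subset\Sigma$ be a bounded Borel set on which one of the two series is bounded. It suffices to show that the other converges a.e.\ on $F$. For a small $\eps>0$, let $\cI$ be the family of cubes with $\ell(I)\le1/4$ and $m(\Delta_I\setminus F)\le\eps\,m(\Delta_I)$. If $x$ is a density point of $F$ and $C$ is fixed, then every sufficiently small $I$ with $\dist(x,\Delta_I)\le C\ell(I)$ belongs to $\cI$.

Suppose that $S$ is bounded on $F$. Then
\begin{equation}\label{pack}
\sum_{I\in\cI}\gamma_I\,m(\Delta_I)<\infty ,
\end{equation}
since the sum is at most $2\int_FS\,dm$. By integration, for a.e.\ $x$ the sum of $\gamma_I$ over those $I\in\cI$ with $\dist(x,\Delta_I)\le C\ell(I)$ is finite. The points of $A_k(x)$ lie at height comparable to $2^{-k}$ above $\Sigma$. So $A_k(x)$ is covered by boxes $Q_I$ with $\ell(I)\approx2^{-k}$ and $\dist(x,\Delta_I)\le C\ell(I)$. Subadditivity gives $\sum_kc_k(x)<\infty$ a.e.\ on $F$.

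Suppose instead that $\sum_kc_k$ is bounded on $F$. Divide each $I\in\cI$ into a fixed large number of congruent subcubes $I'$. The number can be chosen, depending only on $n$, $a$ and $L$, so that for every $x\in\Delta_{I'}$ the part of $Q_I$ above $\overline{I'}$ is covered by the sets $A_k(x)$ with $2^{-k}\approx\ell(I)$. If $\eps$ is small, $F$ occupies at least half of each $\Delta_{I'}$. Therefore
$$
\gamma_I\,m(\Delta_I)\lesssim\int_{F\cap\Delta_I}\ \sum_{k:\,2^{-k}\approx\ell(I)}c_k\,dm .
$$
Summing over $I\in\cI$ gives \eqref{pack} again. Hence $S<\infty$ at almost every density point of $F$.
\end{proof}

We say that a path started in $\om$ \emph{ends through $D$} if $\tau<\infty$, $\xi_\tau\in\Sigma$, and $\xi_t\in D$ for all $t<\tau$ close to $\tau$.

\begin{lemma}[\bf Paths Ending through a Graph Domain]\label{Lend}
Let $N\subset\Sigma$ be a Borel set with $H^n(N)=0$. Almost surely, if the path ends through $D$, then $\xi_\tau\in K_*\setminus N$ and $\Lambda$ is a closed hemisphere.
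\end{lemma}

\begin{proof}
By the Markov property at rational times, it suffices to consider paths that start in $D\cap\om$ and satisfy $\tau=\tau_D$. For these, $S(\xi_\tau)<\infty$ a.s., by Lemma \ref{Ltest}(a). The set $\{x\in\Sigma\cap\pom:S(x)<\infty\}\setminus K_*$ is $H^n$-null by Lemma \ref{Lbox} and \eqref{dens}. Thus $\xi_\tau\in K_*\setminus N$ a.s., by Theorem \ref{TLip}(d).

By the same theorem and Rademacher's theorem, $\Sigma$ a.s.\ has a tangent plane at $\xi_{\tau_D}$, with inner normal $\mathbf n$, and then $\Lambda\subset\{v:v\cdot\mathbf n\ge0\}$. For the reverse inclusion, fix $v\in\mathbb S^n$, $a<1/2$ and $\rho>0$. Let $F$ be the set of $x\in\Sigma$ with $(x+\Gamma_{2a}(v))\cap B(x,4\rho)\subset D$. Let $\cG$ be the set of paths, stopped at $\tau_D$, that have diameter less than $\rho$, end in $F$, and avoid $\xi_{\tau_D}+\Gamma_a(v)$.

Suppose that $\PP^Y(\cG)>1-\eps$, with $\eps$ small. Then $h:=\dist(Y,\Sigma)<\rho$, and by Theorem \ref{TLip}(a) there is $x\in F$ with $|x-Y|\le2h$. We have $B(x+hv,2ah)\subset D$. So with probability at least $c(n,a,L)>0$, the path visits $\oB(x+hv,ah/4)$ before $\tau_D$ and then leaves $D$ in $B(x,ah/4)$. Such a path is not in $\cG$, which is a contradiction for small $\eps$. By Lemma \ref{L01}, a.s.\ no tail belongs to $\cG$. Letting $v$, $a$ and $\rho$ run through countable dense sets, we conclude that the closed set $\Lambda$ contains $\{v:v\cdot\mathbf n>0\}$.
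\end{proof}

\begin{lemma}[\bf One-Sided Approach]\label{Lside}
Almost surely, if $\tau<\infty$ and $\xi_\tau\in\Sigma\cap E_*$, then the path ends through one of the two graph domains bounded by $\Sigma$.
\end{lemma}

\begin{proof}
Fix $j$ and put $F:=\Sigma\cap E_j$. Constants may now depend on $j$. Let $\cG$ be the set of paths, stopped at $\tau<\infty$, that have diameter less than $1/j$, end in $F$, and meet $\Sigma$ at times $t<\tau$ arbitrarily close to $\tau$. By Lemma \ref{L01} it suffices to show that $\PP^Y(\cG)\le1-c$ for all $Y\in\om$. By the Markov property at $T_\Sigma$ we may assume that $Y\in\Sigma\cap\om$. We may also assume that $r:=\dist(Y,F)<1/j$, and we have $r>0$.

Since $H^n_\infty(E\cap\oB(Y,2r))\ge r^n/j$, there are a side of $\Sigma$, which we call $D$, and a dyadic cube $J$ with $\ell(J)\approx r$ and $\dist(Y,\Delta_J)\lesssim r$, such that
$$
H^n_\infty(E\cap R_J)\gtrsim r^n,\qquad\text{where }R_J:=\Phi\big(\overline J\times[0,\ell(J)]\big).
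$$
Recall \eqref{trunc}. The set $R_J$ is covered by $\overline{\Delta_J}$, the boxes $Q_I$ with $I\in\cI_J$, and the sets $R_I$ with $I\subset J$ maximal among the cubes not in $\cI_J$. For these maximal cubes, $f_J>1$ on $\Delta_I$. So \eqref{content} gives
$$
r^n\lesssim H^n(E\cap\Delta_J)+\int_{\Delta_J}f_J\,dH^n .
$$
The bounded function $1_E+f_J$ is therefore $\gtrsim1$ on a subset of $\Delta_J$ of measure $\gtrsim r^n$. By Theorem \ref{TLip}(d) and Lemma \ref{Lhit}, for every $X\in Q_J$,
$$
1\lesssim\hm_D^X(E\cap\Delta_J)+\int f_J\,d\hm_D^X\lesssim\PP^X(T_E\le\tau_D).
$$

Consequently, with probability $\gtrsim1$ the path from $Y$ reaches $Q_J$, at a time $\sigma$, without leaving $B(Y,r/2)\cup D$, and then hits $E$ no later than its next visit to $\Sigma$. Consider such a path. If $\tau\le\sigma$, then $\xi_\tau\notin F$. If $\tau>\sigma$, then the path does not meet $\Sigma$ during $[\sigma,\tau)$. In both cases it is not in $\cG$.
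\end{proof}

\begin{lemma}[\bf Covering by Graphs]\label{Lcover}
The set $K_*$ is contained in a countable union of Lipschitz graphs. Moreover $\hm|_{K_*}\ll H^n$, and $\Lambda$ is a closed hemisphere a.s.\ on $\{\tau<\infty,\ \xi_\tau\in K_*\}$.
\end{lemma}

\begin{proof}
Fix $v$, $a$ and $j$. If $y\in E_j\cap(x+\Gamma_{a/2}(v))$ and $|x-y|<1/j$, then $\oB(y,a|x-y|/4)\subset x+\Gamma_a(v)$. By \eqref{content}, there is then $k$ with $2^{-k}\approx|x-y|$ and $c_k(x,v,a)\ge\delta$, where $\delta=\delta(n,a,j)>0$. Let $F$ be the set of $x\in E_j$ with $c_k(x,v,a)<\delta$ for all $k\ge i$. Any two sufficiently close points $x,y\in F$ satisfy $\pm(y-x)\notin\Gamma_{a/2}(v)$. So every subset of $F$ of small diameter lies on a Lipschitz graph. Countably many such sets $F$ cover $K_*$, which proves the first assertion. The other two follow by applying Lemmas \ref{Lside} and \ref{Lend} to each graph.
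\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
The sufficiency in Theorem \ref{T1} is contained in the following claim.

\begin{claim}\label{cl0}
If $F\subset K$ is Borel and $H^n(F)>0$, then $\hm(F\cap\Sigma)>0$ for some Lipschitz graph $\Sigma$.
\end{claim}

By Theorem \ref{TGMT}(a) and the upper density bound \cite[Theorem 6.2]{Ma}, we may pass to a subset and assume the following. The measure $\mu:=H^n|_F$ is finite and nonzero, $\mu(B(x,r))\le Cr^n$ for all balls, and $\sum_kc_k(\cdot,v,a)$ is bounded on $F$ for one pair $(v,a)$. By \eqref{content}, $2^{kn}\mu(A_k(x,v,a))\lesssim c_k(x,v,a)$. Since $y\in A_k(x,v,a)$ if and only if $x\in A_k(y,-v,a)$, Fubini's theorem gives
$$
\int\sum_k2^{kn}\mu\big(A_k(y,-v,a)\big)\,d\mu(y)=\int\sum_k2^{kn}\mu\big(A_k(x,v,a)\big)\,d\mu(x)<\infty .
$$
So at almost all of its points, $F$ has density zero in the double cone with axis $v$. By Theorem \ref{TGMT}(b), $F$ is $n$-rectifiable.

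Hence $F$ meets some $C^1$ hypersurface in a set of positive measure. Let $x_0\in F$ be a density point of this intersection. The vector $v$ is not tangent to the hypersurface at $x_0$, since otherwise $\mu(A_k(x_0,v,a))\gtrsim2^{-kn}$ for all large $k$. Near $x_0$ the hypersurface therefore coincides with a Lipschitz graph $\Sigma$ whose vertical direction is $v$, and $H^n(F\cap\Sigma)>0$. After decreasing $a$, Lemma \ref{Lbox} shows that $S<\infty$ a.e.\ on $F\cap\Sigma$. Lemma \ref{Ltest}(b) now proves the claim.

Among the Borel subsets of $K$ that are covered by countably many Lipschitz graphs, choose one, $K'$, of maximal $\hm$-measure. By the claim, $H^n(K\setminus K')=0$. Thus $K$ is $n$-rectifiable, and $H^n(K\setminus K_*)=0$ by \eqref{dens}. Together with the claim and Lemma \ref{Lcover}, this proves Theorem \ref{T2}(a) and (b).

Suppose that Theorem \ref{T2}(c) fails. By the Radon--Nikodym theorem there are $j$ and a Borel set $F'\subset F$, lying in the boundary of the component of $X_j$, such that $0<H^n(F')<\infty$ and $H^n|_{F'}\ll\hm^{X_j}$. By Theorem \ref{T7} and \eqref{dens}, there is a Lipschitz graph $\Sigma$ for which $F'\cap\Sigma\cap E_*$ has positive $H^n$-measure, and hence positive harmonic measure. By Lemmas \ref{Lside} and \ref{Lend}, almost every path that ends in this set ends in $K_*$. This contradicts $F\cap K_*=\varnothing$.

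Finally, let $F\subset\pom$ be Borel with $H^n(F\setminus K)>0$. By Theorem \ref{TGMT}(a), $F\setminus K$ has a compact subset of positive finite measure. By Theorem \ref{T2}(c), that set has a subset of full $H^n$-measure and zero harmonic measure. So $H^n|_F\not\ll\hm$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Vertices of truncated cones in $\om$ that lie on $\pom$ belong to $K$. Conversely, let $x\in K$ satisfy the hypothesis, with $\sum_kc_k(x,v,a)<\infty$. If $x+\Gamma_{a/2}(v)$ contained points of $\pom$ arbitrarily close to $x$, then $c_k(x,v,a)\not\to0$, as in the proof of Lemma \ref{Lcover}. So a truncation of this cone lies either in $\om$ or in $E$, and the convergence of the series excludes the second case. Now apply Theorem \ref{T1}.
\end{proof}

We turn to the paths that do not end in $K_*$. Fix a unit vector $e$, which we take to be vertical, and $0<a\le1/40$. Put
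$$
\Gamma:=\Gamma_a(e),\qquad\Gamma':=\Gamma_{20a}(e),\qquad M:=2/a .
$$
\emph{In the rest of this section, implicit constants depend only on $n$ and $a$.} Call a path \emph{exceptional} if it starts in $\om$, $\tau<\infty$, $\xi_\tau\notin K_*$, and
$$
\xi_\tau\notin\xi_t+\Gamma'\qquad\text{for all }t\in[0,\tau).
$$
Call every other path \emph{ordinary}. For an open set $U$, define
$$
w(Y):=\PP^Y(\text{ordinary}),\qquad w_U(Y):=\PP^Y(\text{ordinary, or }\tau<\tau_U).
$$
Thus $w\le w_U$, and $w=1$ on $E$. Tails of exceptional paths are exceptional. So for every stopping time $\sigma$,
\begin{equation}\label{super}
w(X)\ge\EE^X\big[w(\xi_\sigma);\ \sigma<\tau\big],\qquad w_U(X)\ge\EE^X\big[w_U(\xi_\sigma);\ \sigma<\tau_U\big].
\end{equation}
For the second inequality, note that the event defining $w_U$ has already occurred if $\tau\le\sigma<\tau_U$.

Since $\Gamma'$ is open, an ordinary path started in $\om$ has an ordinary tail at every small time $s>0$. Hence, on $\om$, $w$ is the increasing limit as $s\downarrow0$ of the continuous functions $Y\mapsto\EE^Y[w(\xi_s);s<\tau]$. It is therefore lower semicontinuous there. Exhausting the open set $\om\cap\{w>\eta\}$ by compact sets and using \eqref{super}, we obtain
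\begin{equation}\label{doob}
\PP^X\big(w(\xi_t)>\eta\text{ for some }t<\tau\big)\le w(X)/\eta .
\end{equation}

The next lemma says that where $w$ is very small, a moderately small probability of hitting $E$ must become very small at the next scale.

\begin{lemma}[\bf Self-Improvement]\label{Lgap}
There is $\eta_0=\eta_0(n,a)\in(0,1/2)$ such that
$$
p(Y,Mr)\le\eta_0\qquad\Longrightarrow\qquad\kappa(Y,r)+p(Y,r)\lesssim w(Y).
$$
\end{lemma}

\begin{proof}
The hypothesis forces $Y\in\om$. Let $r_k:=M^{-k}r$ and $\sigma_k:=\tau_{B(Y,r_k)}$ for $k\ge-1$. For $k\ge0$, let $b_k:=\oB(Y-a^{-1}r_ke,r_k)$. This ball lies in $B(Y,r_{k-1})\setminus\oB(Y,r_k)$, and $B(Y,4r_k)\subset Z+\Gamma'$ for every $Z\in b_k$. Let $\rho_k$ be the first time after $T_{b_k}$ at which the path is in $\oB(Y,2r_k)$. By scaling, $\PP^Y(\rho_k<\sigma_{k-1})$ is a constant in $(0,1)$, which we call $2\eta_0$.

The hypothesis gives $\PP^Y(\rho_k<\min(\sigma_{k-1},\tau))\ge\eta_0$. By \eqref{lower}, with conditional probability $\gtrsim\kappa(Y,r_k)$ the path then hits $E$ before it leaves $B(Y,4r_k)$. Such a path is ordinary, because it has visited $b_k$, and it satisfies $\sigma_k<\tau<\sigma_{k-1}$. These events are disjoint for different $k$, so
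$$
\sum_{k\ge0}\kappa(Y,r_k)\lesssim w(Y).
$$
Finally, $p(Y,r_k)\le p(Y,r_{k+1})+C\kappa(Y,r_k)$ by \eqref{pk}, and $p(Y,r_k)=0$ for large $k$. Summing over $k$ completes the proof.
\end{proof}

\begin{lemma}[\bf Abundance of Ordinary Paths]\label{Lmain}
There is $\eps=\eps(n,a)>0$ such that $w>\eps$ everywhere in $\om$.
\end{lemma}

\begin{proof}
By \eqref{upper}, we can fix $\eta_1=\eta_1(n,a)>0$ with the following property: if $\kappa(y,8Mt)\le\eta_1$, then
\begin{equation}\label{eta1}
\text{the mean of }\PP^Y\big(\tau<\tau_{B(y,8Mt)}\big)\text{ over }Y\in\oB(y+te,at/8)\text{ is at most }\eta_0/2 .
\end{equation}
We shall take $\eta>0$ small depending on $n$ and $a$, and then $\eps$ small depending on $n$, $a$ and $\eta$. Implicit constants do not depend on $\eta$ or $\eps$.

Suppose that $w\le\eps$ at some point of $\om$, which we take to be the origin. The nondecreasing function $p(0,\cdot)$ vanishes near $0$ and tends to $\PP^0(\tau<\infty)\ge1-\eps>\eta_0$. Our definitions are invariant under dilation, so we may assume that $p(0,1/2)\le\eta_0<p(0,1)$. Let $r_0:=1/(2M)$. Lemma \ref{Lgap} and then \eqref{pk} give, for small $\eps$,
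\begin{equation}\label{start}
p(0,r_0)\lesssim\eps,\qquad\kappa(0,1)\gtrsim1 .
\end{equation}
We shall contradict the second inequality.

Let $T:=100/a$, and let $\cA$ be the set of $y\in B(0,4)$ such that
\begin{align}
&\kappa(y+te,2at)\le\eta&&\text{for all }0<t\le T,\label{A1}\\
&\kappa(y,r)\le\eta_1\ \Longrightarrow\ \kappa\big(y,r/(8M)\big)\le\eta&&\text{for all }0<r\le1.\label{A2}
\end{align}

We first check that $0\in\cA$. By \eqref{pk} and \eqref{start}, $\kappa(0,r)\lesssim\eps$ for $r\le r_0/4=1/(8M)$. This gives \eqref{A2}, and also \eqref{A1} for $t\le t_0:=r_0/8$. Let $t_0<t\le T$ and $b:=\oB(t_0e,at_0/2)$. With probability $\gtrsim1$, the path from $0$ reaches $b$ before leaving $B(0,r_0)$, and then travels inside $\Gamma$ to $\oB(te,at/2)$. By \eqref{lower}, with conditional probability $\gtrsim\kappa(te,2at)$ it then hits $E$ before leaving $B(te,8at)\subset\Gamma'$. For such a path, either $\tau<\tau_{B(0,r_0)}$ or $\xi_\tau\in\xi_0+\Gamma'$. Hence $\kappa(te,2at)\lesssim p(0,r_0)+w(0)\lesssim\eps$, and so $0\in\cA$.

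Write $\Gamma=\{(y,t):t>L|y|\}$, where $1\le L\le1/a$. The set
$$
D:=\bigcup_{y\in\cA}(y+\Gamma)
$$
is a graph domain $\{t>\varphi(y)\}$, where $\varphi$ is $L$-Lipschitz and $-4\le\varphi(y)\le L|y|$. Let $\Sigma:=\partial D$ and
$$
U:=\{(y,t):\ |y|<10,\ \varphi(y)<t<30L\}.
$$
Then $D\cap B(0,10)\subset U\subset B(0,T/2)$, and $U$ is star-shaped with respect to $B(25Le,1)$. So Theorem \ref{TLip} holds in $U$ with constants depending only on $n$ and $a$.

We have $w_{B(0,r_0)}(0)\le w(0)+p(0,r_0)\lesssim\eps$. By \eqref{super} with $\sigma=T_b$, there is $X\in b$ with $w_{B(0,r_0)}(X)\lesssim\eps$. Thus
\begin{equation}\label{pole}
X\in U\cap\om,\qquad\dist(X,\partial U)\gtrsim1,\qquad w(X)+p(X,r_0/2)\lesssim\eps .
\end{equation}
We shall show that the path from $X$ is unlikely to hit $E$ inside $U$, and also unlikely to leave $U$ near the origin.

\begin{claim}\label{cl1}
$w_U(X)\lesssim\eps/\eta$.
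\end{claim}

\begin{proof}[Proof of Claim \ref{cl1}]
Fix $\eta_2=\eta_2(n,a)>0$ so small that $\kappa(Y,r)\le\eta_2$ and $|y-Y|\le r/2$ imply $\kappa(y,r/2)\le\eta_1$. For $Y\in U$, let
$$
R(Y):=\sup\{r\in(0,1]:\ \kappa(Y,r)\le\eta_2\}.
$$
Put $\theta:=a/(128M)$. We first show that $R(Y)>0$ and
\begin{equation}\label{R1}
\kappa\big(Y,\theta R(Y)\big)\lesssim\eta,\qquad Y\in U .
\end{equation}
There are $y\in\cA$ and $t>0$ with $Y\in B(y+te,at)$, and $t\le T$ because $U\subset B(0,T/2)$. Let $t':=\min(at,1)\approx t$. By \eqref{A1}, $\kappa(Y,t')\lesssim\eta$, so $R:=R(Y)\ge t'$ if $\eta$ is small. If $t\ge R/(128M)$, then $\theta R\le t'\le R$, and \eqref{R1} follows. Otherwise $|Y-y|<R/(64M)$. Choose $r\in(R/2,R]$ with $\kappa(Y,r)\le\eta_2$. Then $\kappa(y,r/2)\le\eta_1$, so $\kappa(y,r/(16M))\le\eta$ by \eqref{A2}. Since $\oB(Y,\theta R)\subset\oB(y,r/(16M))$, we get \eqref{R1} in this case too.

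If $Y,Y'\in U$ and $|Y-Y'|\le\theta R(Y)/2$, then \eqref{R1} gives $\kappa(Y',\theta R(Y)/2)\lesssim\eta$, and so $R(Y')\ge\theta R(Y)/2$. Put $s:=\theta^2/4$. Applying this observation twice, we find
\begin{equation}\label{R2}
\tfrac{\theta}{2}R(Y)\le R(Y')\le\tfrac2\theta R(Y)\qquad\text{if }Y,Y'\in U,\ |Y-Y'|\le sR(Y).
\end{equation}

Now consider the sets
$$
O:=\{Y\in U\cap\om:\ w(Y)\le\eta\},\qquad O':=\{Y\in O:\ p(Y,sR(Y))\le\eta_0\}.
$$
Since $s\le r_0/2$, \eqref{pole} shows that $X\in O'$. For $Y\in O'$, we combine \eqref{pk}, Lemma \ref{Lgap} and \eqref{R1} to obtain
\begin{equation}\label{improve}
p\big(Y,\theta R(Y)\big)\le p\big(Y,sR(Y)/M\big)+C\kappa\big(Y,\theta R(Y)\big)\le C\eta\le\eta_0/2 .
\end{equation}

We deduce that $O'$ is relatively open and closed in $O$. Fix $Y\in O$, and let $Y'\in O$ tend to $Y$. For each $r>0$, the function $h_r(Y'):=\PP^{Y'}(\tau<\tau_{B(Y,r)})$ is harmonic near $Y$, so it tends to $p(Y,r)$. By \eqref{R2}, for $Y'$ close to $Y$,
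$$
B(Y',sR(Y'))\subset B(Y,\theta R(Y)),\qquad B(Y,sR(Y))\subset B(Y',\theta R(Y')).
$$
If $Y\in O'$, the first inclusion and \eqref{improve} give $p(Y',sR(Y'))\le h_{\theta R(Y)}(Y')\le\eta_0$ for $Y'$ close to $Y$. So $O'$ is open in $O$. If instead the points $Y'$ are in $O'$, the second inclusion and \eqref{improve} give $h_{sR(Y)}(Y')\le\eta_0/2$, and in the limit $Y\in O'$. So $O'$ is closed in $O$.

Consider a path from $X$ such that $\tau<\tau_U$ and $w(\xi_t)\le\eta$ for all $t<\tau$. By connectedness it stays in $O'$ during $[0,\tau)$. By \eqref{R2}, $R$ is bounded below on the compact set $\xi([0,\tau])\subset U$. So there is $r>0$ with $p(\xi_t,r)\le\eta_0$ for all $t<\tau$. But $\xi_\tau$ is almost surely a regular boundary point of $\om$, and then $p(Y,r)\to1$ as $Y\to\xi_\tau$, for every $r>0$. These paths therefore form a null set. By \eqref{doob}, $\PP^X(\tau<\tau_U)\le w(X)/\eta$, and the claim follows from \eqref{pole}.
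\end{proof}

\begin{claim}\label{cl2}
Let $F:=\Sigma\cap B(0,4)\cap\om$. For each $x\in F$ there is $u=u_x\in(0,1]$ such that $w_U\gtrsim\eta$ on the ball $b_x:=\oB(x+ue,au/8)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl2}]
Let $d:=\min(1,\dist(x,E))>0$. Choose $0<\delta\le ad/100$ so that $y:=x-\delta e\in B(0,4)$. Since $x\in y+\Gamma$ and $x\notin D$, we have $y\notin\cA$. So one of the following holds:
\begin{enumerate}
\item[(i)] $\kappa(y+te,2at)>\eta$ for some $t\le T$;
\item[(ii)] $\kappa(y,8Mt)\le\eta_1$ and $\kappa(y,t)>\eta$ for some $t\le1/(8M)$.
\end{enumerate}
In both cases $E$ meets $\oB(y,2t)$, and so $t\ge d/3$. Let $u:=\min(t,1)$. Then $u\approx t$ and $\delta\le au/16$. The convex set $V:=(x+\Gamma)\cap B(x,2u)$ lies in $U$. It contains the three balls
$$
b_x,\qquad b':=\oB(y+ue/2,\,au/8),\qquad b'':=\oB(y+ue,\,au/8),
$$
each at distance $\gtrsim u$ from $\partial V$.

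In case (i), start the path at any point of $b_x$. With probability $\gtrsim1$ it visits $b'$ and then $b''$ without leaving $V$, and then travels to $\oB(y+te,at/8)$ inside $\bigcup_{u\le q\le t}B(y+qe,aq)$. By \eqref{lower}, with conditional probability $\gtrsim\eta$ it then hits $E$ before leaving $B(y+te,8at)$. Consider such a path. If $\tau$ comes no later than this visit to $b''$, then $\tau<\tau_U$. Otherwise the path has visited a point $Z\in b'$ before $\tau$, and $\xi_\tau\in B(y+qe,8aq)$ for some $q\ge u$. Then
$$
\xi_\tau-Z\in B\big((q-u/2)e,\,9aq\big)\subset\Gamma' ,
$$
so the path is ordinary. Hence $w_U\gtrsim\eta$ on $b_x$.

In case (ii) we have $u=t$. For $Y\in b''$, both $B(Y,3Mt)\subset B(y,8Mt)$ and $\oB(y,t)\subset\oB(Y,3t)$ hold. By \eqref{eta1}, $p(Y,3Mt)\le\eta_0$ on a subset of $b''$ of at least half its volume. On that subset Lemma \ref{Lgap} gives
$$
w_U(Y)\ge w(Y)\gtrsim\kappa(Y,3t)\gtrsim\kappa(y,t)>\eta .
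$$
The transition density at time $t^2$ of Brownian motion killed outside $V$ is $\gtrsim t^{-n-1}$ on $b_x\times b''$. So \eqref{super} with $\sigma=t^2$ gives $w_U\gtrsim\eta$ on $b_x$.
\end{proof}

We can now finish the proof of the lemma. By the $5r$-covering lemma, there are points $x_i\in F$ such that the balls $B_i:=B(x_i,u_{x_i})$ are disjoint and the balls $5B_i$ cover $F$. Write $b_i:=b_{x_i}$. By Theorem \ref{TLip}(c) and \eqref{equil}, followed by Theorem \ref{TLip}(a),
$$
\hm_U^X(5B_i)\lesssim\PP^X(T_{b_i}<\tau_U)\lesssim\PP^X\big(T_{b_i}<\tau_U,\ \xi_{\tau_U}\in B_i\big).
$$
The events on the right are disjoint. We sum over $i$, apply \eqref{super} to the hitting times of finite unions of the $b_i$, and use the two claims. This gives
$$
\hm_U^X(F)\lesssim\PP^X\big(T_{b_i}<\tau_U\text{ for some }i\big)\lesssim w_U(X)/\eta\lesssim\eps/\eta^2 .
$$

Consider a path from $X$ with $\tau<\tau_{B(0,4)}$. Since $\partial U\cap B(0,4)\subset\Sigma$, there are three possibilities: $\tau<\tau_U$; or $\tau>\tau_U$, and then $\xi_{\tau_U}\in F$; or $\tau=\tau_U$, and then the path ends through $D$. In the last case Lemma \ref{Lend} shows that a.s.\ $\xi_\tau\in K_*$, so that the path is ordinary. By \eqref{lower},
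$$
\kappa(0,1)\lesssim\PP^X\big(\tau<\tau_{B(0,4)}\big)\le w_U(X)+\hm_U^X(F)\lesssim\eps/\eta^2 .
$$
For small $\eps$ this contradicts \eqref{start}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The case $\xi_\tau\in K_*$ is part of Lemma \ref{Lcover}. Suppose that $\tau<\infty$, $\xi_\tau\notin K_*$ and $\Lambda\ne\mathbb S^n$. Since $\Lambda$ is closed, it is disjoint from the closure of $-\Gamma_{20a}(e)$ for some rational $a\le1/40$ and some $e$ in a fixed countable dense subset of $\mathbb S^n$. Then $\xi_\tau\notin\xi_t+\Gamma_{20a}(e)$ for all $t<\tau$ close to $\tau$. In other words, some tail of the path is exceptional for the pair $(e,a)$. By Lemmas \ref{Lmain} and \ref{L01}, this has probability zero for each of the countably many pairs.
\end{proof}

\section{Counterexamples}\label{Scounter}

Our first example shows that absolute continuity can hold where there are no cone points, and hence where no approximation by interior Lipschitz domains is possible. It is modeled on the second example of \cite[Section 5]{ABHM}, and it exhibits the exact threshold at which absolute continuity is lost.

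\begin{example}
Let $D$ be the upper half-space, let $\Sigma=\rn\times\{0\}$, and let $0<\eps_k\le1/8$. Define
$$
\om:=D\setminus\bigcup_{k\ge1}\ \bigcup_{m\in\mathbb Z^n}\oB\big(2^{-k}(m,1),\ 2^{-k}\eps_k\big).
$$
The balls are disjoint, $\om$ is connected, and $\pom$ is $n$-rectifiable. The boundary has locally finite measure exactly when $\sum_k\eps_k^n<\infty$. A ball of radius $\eps\le1/8$ has capacity comparable to $g(\eps)$, where $g(\eps)=\eps^{n-1}$ for $n\ge2$ and $g(\eps)=1/\log(1/\eps)$ for $n=1$. Hence $g(\eps_k)\lesssim\gamma_I\lesssim g(\eps_k)+g(\eps_{k+1})$ when $\ell(I)=2^{-k}$, $k\ge1$. All points of the spheres belong to $K$. So Lemma \ref{Ltest} and Theorem \ref{T1} give
$$
\sum_kg(\eps_k)<\infty\ \Longrightarrow\ H^n|_{\pom}\ll\hm,\qquad\quad\sum_kg(\eps_k)=\infty\ \Longrightarrow\ \hm(\Sigma)=0 .
$$
Both cases occur with locally finite measure.

For a.e.\ $y\in\rn$ the sequence $(2^ky)$ is dense modulo $\mathbb Z^n$. For such $y$, every truncated cone in $D$ with vertex $(y,0)$ contains centers of the removed balls. Thus, whatever the radii, almost no point of $\Sigma$ is a cone point of $\om$, and the boundary of any Lipschitz subdomain of $\om$ meets $\Sigma$ in a null set. In particular, the hypothesis of Corollary \ref{C1} cannot be dropped.
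\end{example}

The second example, also noted in \cite{AAM}, shows that $K_*$ cannot be replaced by $K$ in Theorems \ref{T2}(b) and \ref{T3}.

\begin{example}
Let $n-1<s<n$, let $E\subset\rn\times\{0\}$ be a compact Ahlfors $s$-regular set, and let $\om=\ree\setminus E$. Every point of $E$ is a cone point, so $K=E$. The set $E$ has positive capacity, so $\hm(K)>0=H^n(K)$. Here $K_*=\varnothing$, and by Theorem \ref{T3} almost every path that hits $E$ has $\Lambda=\mathbb S^n$. The same example shows that the $n$-dimensional content density in the definition of $K_*$ cannot be replaced by an $s$-dimensional one with $s<n$, nor by capacity density.
\end{example}

\appendix

\section{A Two-Phase Theorem}\label{App}

Bishop \cite{Bi1} characterized the mutual singularity of the harmonic measures of two disjoint planar domains by a weak double cone condition. Theorem \ref{T1} and the two-phase theorem of Azzam, Mourgoglou, Tolsa and Volberg give the corresponding statement in higher dimensions.

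\begin{theorem}
Let $\om_1,\om_2\subset\ree$, $n\ge2$, be disjoint connected open sets, with harmonic measures $\hm_1$ and $\hm_2$. Then $\hm_1\perp\hm_2$ if and only if $H^n\big(K(\om_1)\cap K(\om_2)\big)=0$.
\end{theorem}

\begin{proof}
By Theorem \ref{T1}, the restriction of $H^n$ to $K(\om_1)\cap K(\om_2)$ is absolutely continuous with respect to both measures. So it vanishes if they are mutually singular.

If they are not, then they are mutually absolutely continuous on a Borel set $F\subset\pom_1\cap\pom_2$ with $\hm_1(F)>0$. By \cite[Theorem 1.1]{AMTV}, such a set contains an $n$-rectifiable set $F'$ with $\hm_1(F\setminus F')=0$, on which both $\hm_1$ and $\hm_2$ are mutually absolutely continuous with $H^n$. Then $H^n(F')>0$, and by Theorem \ref{T1} almost every point of $F'$ lies in $K(\om_1)\cap K(\om_2)$.
\end{proof}

\end{document}
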